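# Toric Fano manifolds are rigid under Fano deformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the problem of global rigidity for toric Fano manifolds. Namely, if one fiber of a smooth family of complex Fano manifolds over a connected base is toric, then all fibers are isomorphic. To prove this we show that a smooth Fano limit $X$ of a toric manifold carries a log canonical anticanonical boundary with $\dim X+\rho(X)$ components.

## 1. Introduction

This paper is about specializations of toric varieties. Let $X'$ be a toric Fano manifold. Bien and Brion [BB] proved that $H^1(X',T_{X'})=0$, so small deformations of $X'$ are trivial (see [dFH] for singular varieties). Local rigidity, however, does not control limits. For instance, the flag manifold $\mathbb P(T_{\mathbb P^3})$ is locally rigid and yet specializes to a non-homogeneous Fano manifold (see [Li2]).

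A Fano manifold is *rigid under Fano deformation* if every connected smooth family of Fano manifolds containing it has all fibers isomorphic.

**Question 1.1.** Is every toric Fano manifold rigid under Fano deformation?

For $\mathbb P^n$ this follows from [KO], and the property passes to products [Li1]. It is also known for rational homogeneous spaces of Picard number one, with one exception [HM], [PP], for complete flag manifolds [WW], and for wonderful group compactifications [FL]. A limit of toric manifolds is toric when the toric boundary extends to a relative normal crossing divisor [AWZ]. In families of singular Fano varieties the toric locus is constructible but need not be closed [JM]. To our knowledge Question 1.1 has remained open. We answer it in every dimension.

**Theorem 1.2.** *Let $\mathcal X\to B$ be a smooth projective morphism to a connected scheme of finite type over $\mathbb C$, all of whose fibers are Fano manifolds. If one closed fiber is toric, then all closed fibers are isomorphic.*

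**Corollary 1.3.** *Let $\mathcal E$ be a nef vector bundle on $\mathbb P^m$ with $c_1(\mathcal E)\le m$. If $\mathcal E$ is a specialization of direct sums of line bundles, then it is such a sum.*

Indeed, $\mathbb P(\mathcal E)$ is Fano, hence toric. Its horizontal invariant divisors are $\operatorname{rk}\mathcal E$ relative hyperplanes without a common point, and they split $\mathcal E$.

Both smoothness and the Fano condition are needed. Scaling the Euler sequence degenerates $\mathbb P^m\times\mathbb P^m$ to the weak Fano manifold $\mathbb P(T_{\mathbb P^m}\oplus\mathcal O)$, which is not toric for $m\ge2$. Next, take the $\mathbb P^3$-bundle over $\mathbb P^3$ with base coordinates $u_0,\dots,u_3$ of degree $(1,0)$ and fiber coordinates $v_1,v_2,v_3$ of degree $(0,1)$ and $y$ of degree $(1,1)$. The equation $ty=u_1v_1+u_2v_2+u_3v_3$ degenerates $\mathbb P^3\times\mathbb P^2$ to a non-toric Fano fivefold with one node.

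We deduce Theorem 1.2 from the characterization of toric varieties by boundaries with many components. To prove that our boundary is log canonical, we attach to each divisorial valuation a nonzero polynomial whose degree is the log discrepancy, and we count its linear factors.

The polynomial comes from equivariant localization on arcs in the spectrum of the Cox ring. That such arcs account for Batyrev's quantum relations [Ba] is an idea of Givental [Gi], made algebraic for toric varieties by Arkhipov and Kapranov [AK]; see also [Bra]. Our finite-dimensional models follow Grinberg–Kazhdan [GK] and Drinfeld [Dr]. We also rely on Landi's recent preprint [La], which bounds minimal log discrepancies.

## 2. Preliminaries

### Notation

The ground field is $\mathbb C$. We write $a(F,X)$ for the log discrepancy of a divisor $F$ over $X$, and $\mathcal L_lX$, $\mathcal LX$ for the schemes of $l$-jets and of arcs, with parameter $z$.

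For $X$ smooth, a *cylinder* is the preimage in $\mathcal LX$ of a closed subset of some $\mathcal L_lX$, and its codimension is computed there. It is *invariant* if it is stable under the rotations $z\mapsto\lambda z$. For an irreducible cylinder $C$ and a section $f$ of a line bundle, $\operatorname{ord}_Cf$ is the order of $f$ along a general arc of $C$. By [ELM], for every $F$ and $k\ge1$ there is an irreducible invariant cylinder $C$ with
$$\operatorname{ord}_C=k\operatorname{ord}_F,\qquad \operatorname{codim}C=k\,a(F,X).\tag{1}$$

The next two statements were conjectured by Shokurov.

**Theorem 2.1** (special case of [BMSZ, Theorem 1.2]). *Let $X$ be a projective manifold and let $D_1,\dots,D_N$ be nonzero effective integral divisors, where $N=\dim X+\rho(X)$. If $(X,\sum D_i)$ is log canonical and $K_X+\sum D_i\sim0$, then $X$ is toric.*

**Theorem 2.2** ([La]). *Every closed point of a klt variety $Y$ is the center of a divisor $F$ with $a(F,Y)\le\dim Y$.*

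### The family

Let $X'$ be a toric fiber in Theorem 1.2. Since $H^1(X',T_{X'})=0$, the scheme $\operatorname{Isom}_B(X'\times B,\mathcal X)$ is smooth over $B$. So its image is open, and we must show that the image is closed.

After base change we may assume that the base is a smooth affine curve $\Delta$ with a point $0=\operatorname{div}(t)$, and that the family is trivial with fiber $X'$ away from $0$. We shrink $\Delta$ whenever convenient. It suffices to show that the central fiber $X$ is toric, since then $X$ is locally rigid.

Put $n=\dim X$, $\rho=\rho(X)$ and $N=n+\rho$. By [KO] we may assume $\rho\ge2$. We identify the cohomology rings of all fibers and put $M=\operatorname{Pic}X=\operatorname{Pic}X'$. Let $w_1,\dots,w_N\in M$ be the classes of the invariant prime divisors of $X'$, so that $\theta:=-K_X=\sum w_i$. Call $J\subset\{1,\dots,N\}$ a *face* if the corresponding divisors of $X'$ have a common point. Put
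$$w_J=\prod_{j\in J}w_j,\qquad J(\gamma)=\{j\mid w_j\cdot\gamma<0\}\quad(\gamma\in M^\vee_{\mathbb R}).$$

We use three standard facts about $X'$.

- **(T1)** In $H^*(X,\mathbb Z)$ the class $w_J$ is zero if $J$ is not a face. If $J$ is a face, it is primitive and has positive anticanonical degree.
- **(T2)** If $\sigma$ is a maximal face, then $\{w_i\}_{i\notin\sigma}$ is a basis of $M$. Every index lies outside some maximal face. The $w_i$ lie in an open half-space, so any two of them are equal or linearly independent.
- **(T3)** For $\gamma\in M^\vee$ we have $\sum(w_i\cdot\gamma)v_i=0$, where the $v_i$ are the primitive generators of the rays of the fan.

The Chow ring of $X$ is generated by divisors. Indeed, the diagonal of $X'\times X'$ is rationally equivalent to a polynomial in divisors pulled back from the factors. This relation specializes to $X\times X$ [Fu, 20.3], and we let it act on cycles of $X$.

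### Cox rings

Choose a basis $H_1,\dots,H_\rho$ of $M$ consisting of relatively very ample line bundles on $\mathcal X$. To get one, start from a basis of ample classes, add a large multiple of the second to the first, and then add large multiples of the new first class to the others.

Put $\mathcal R=\bigoplus_{L\in M}H^0(\mathcal X,L)$. This ring is finitely generated [BCHM, 1.3.2]. Let $R=\bigoplus R_L$ be the Cox ring of $X$.

By [dFH, Theorem 1.1], sections of $L|_X$ extend to $\mathcal X$ if $L|_X\equiv k(K_{\mathcal X}+\Theta)|_X$, where $k>1$, the divisor $\Theta|_X$ is ample, and $(X,\Theta|_X)$ is klt and canonical. For any $L$ we may take $k\gg0$ and a general $\Theta\sim_{\mathbb Q}-K_{\mathcal X}+L/k$. Hence $R=\mathcal R/t\mathcal R$, and
$$\sum_L(\dim R_L)\,e^L=\prod_{i=1}^N(1-e^{w_i})^{-1}.\tag{2}$$

Put $\mathcal Y=\operatorname{Spec}\mathcal R$ and $Y=\operatorname{Spec}R$. The other fibers of $\mathcal Y\to\Delta$ are affine spaces $\mathbb A^N$. The variety $Y$ is Gorenstein and klt, in particular Cohen–Macaulay [Bro], [GOST].

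The torus $T=\operatorname{Hom}(M,\mathbb C^*)$ acts on $\mathcal Y$. The universal torsor $Y^\circ\to X$ is the open subset of $Y$ where some section of an ample class does not vanish. Its complement has codimension at least two. It carries a nowhere vanishing $N$-form $\omega$ of degree $\theta$, and so does the relative torsor in $\mathcal Y$.

Fix general elements $x_i\in R_{w_i}$. For $J\subset\{1,\dots,N\}$, let $(x_J)\subset R$ be the ideal generated by the $x_j$ with $j\in J$, and let $V_J\subset X$ be their common zero set. We use generality only through the following condition:
$$\text{if } j\notin J\text{ and }R_{w_j}\not\subset(x_J),\text{ then }x_j\notin(x_J).\tag{3}$$

In view of Theorem 2.1, Theorem 1.2 reduces to the next statement.

**Proposition 2.3.** *The pair $\big(X,\sum_{i=1}^N\operatorname{div}(x_i)\big)$ is log canonical.*

## 3. Lemmas

### Strata of arcs

Call an arc $\alpha\in Y(\mathbb C[[z]])$ *nondegenerate* if its generic point lies in $Y^\circ$. Since $X$ is proper, we can then write uniquely
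$$\alpha=z^\beta\alpha',\qquad\beta\in M^\vee,\quad\alpha'\in Y^\circ(\mathbb C[[z]]).$$
This means that $f(\alpha)=z^{L\cdot\beta}f(\alpha')$ for $f\in R_L$. We call $\beta$ the *type* of $\alpha$ and write $\bar\alpha$ for the image of $\alpha'$ in $X$. The arcs $\bar\alpha$ that occur with type $\beta$ form the cylinder
$$C_\beta=\{\operatorname{ord}f\ge-L\cdot\beta\ \text{ for all }L\in M,\ f\in R_L\}.$$

**Lemma 3.1.** *If $\beta\ne0$ and $C_\beta\ne\varnothing$, then $\beta\in\overline{NE}(X)$, $\theta\cdot\beta\ge1$, and $\theta\cdot\beta+\operatorname{codim}C_\beta\ge2$.*

*Proof.* We have $L\cdot\beta\ge0$ for every base point free $L$. As $\theta$ is ample, this gives the first two claims. If $C_\beta=\mathcal LX$, then $w_i\cdot\beta\ge0$ for all $i$, and $\sum w_i\cdot\beta\ge2$ by (T3). ∎

A *stratum* is a pair $\xi=(\beta,C)$, where $C\subset C_\beta$ is an irreducible invariant cylinder. Its *level* is
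$$|\xi|=\theta\cdot\beta+\operatorname{codim}C.$$
For $f\in R_L$ put $\operatorname{ord}_\xi f=\operatorname{ord}_Cf+L\cdot\beta\ge0$.

**Lemma 3.2.** *Let $\Sigma\subset Y$ be a $T$-invariant subvariety of codimension $c\ge1$. There is a stratum $\xi$ with $|\xi|\le c$ such that a homogeneous $f\in R$ vanishes on $\Sigma$ if and only if $\operatorname{ord}_\xi f>0$.*

*Proof.* The minimal log discrepancy at a general closed point of $\Sigma$ exceeds the one at its generic point by $\dim\Sigma$ [Am]. By Theorem 2.2 the latter is at most $c$. It is computed by a divisor $F'$ on a $T$-equivariant log resolution of the ideal of $\Sigma$. Thus $\operatorname{ord}_{F'}$ is $T$-invariant.

Its restriction $v$ to $\mathbb C(X)$ is $k\operatorname{ord}_F$ for some $F$ and some integer $k\ge0$. Choose generators $u_j$ of $H_j$ at the center of $v$, and define $\beta$ by $H_j\cdot\beta=\operatorname{ord}_{F'}u_j$. By invariance, $\operatorname{ord}_{F'}$ is the monomial extension of $v$ to $\mathbb C(X)(u_1,\dots,u_\rho)$ with these weights.

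We have $\omega=u^\theta\,\omega_X\wedge\bigwedge_j du_j/u_j$, where $\omega_X$ is a local generator of $K_X$. Hence $a(F',Y)=k\,a(F,X)+\theta\cdot\beta$. Take $\xi=(\beta,C)$ with $C$ as in (1), or with $C=\mathcal LX$ if $k=0$. ∎

### Finite-dimensional models

Let $G\to\Delta$ be the product of Grassmann bundles whose points $b$ consist of an $(n+1)$-dimensional space of sections of $H_1$ and a line of sections of each $H_j$, $j\ge2$. The sum $\Lambda_b$ of these spaces has dimension $N$. We get a $T$-equivariant map
$$\pi\colon\mathcal Y\times_\Delta G\to\Lambda^\vee.$$

Its Jacobian $h=d\pi_1\wedge\dots\wedge d\pi_N/\omega$ is defined locally on $G$ up to a unit. It has degree
$$H=K_X+(n+1)H_1+H_2+\dots+H_\rho.$$
This class is ample, because $K_X+(n+1)H_1$ is nef and $\rho\ge2$. So $\{h\ne0\}$ lies over the torsor, and $\pi$ is étale there.

Over a point $x\in\mathcal X$, the condition $h\ne0$ says that the chosen sections of $H_1$ generate the $1$-jets at $x$ and that the other chosen sections do not vanish at $x$. Hence $\Omega:=\{h\ne0\}/T$ is an affine space bundle over $\mathcal X$.

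Fix $\gamma\in M^\vee$ and put $d=H\cdot\gamma$. For a Noetherian $\mathbb C$-algebra $A$, let $\widetilde{\mathcal S}(A)$ be the set of triples $(b,q,\alpha)$ such that:

- $b\in G(A)$, and $q\in A[z]$ is monic of degree $d$;
- $\alpha\in\mathcal Y(\widehat A)$ lies over the same point of $\Delta$ as $b$, where $\widehat A$ is the completion of $A[z]$ along $p:=zq$;
- $h(\alpha)\in q\,\widehat A^\times$.

This set is empty if $d<0$. Define $\mathcal S=\mathcal S_{\gamma,m}\subset\widetilde{\mathcal S}$ by requiring each coordinate of $\pi(\alpha)$ of degree $H_j$ to be a polynomial in $z$ of degree at most $H_j\cdot\gamma+m$. Write $S=S_{\gamma,m}$ for the fiber over $0\in\Delta$.

*Throughout, $m$ is large in terms of $\gamma$ and of the finitely many cylinders and jet orders under discussion.*

We need a form of Newton's lemma (cf. [El]).

**Lemma 3.3.** *There is $r\ge1$ with the following property. Let $k\ge2r+2$ and $\mathbf a\in\Lambda_b^\vee\otimes\widehat A$. Suppose that $\alpha_k\in\mathcal Y(\widehat A/p^k)$ satisfies $\pi(\alpha_k)\equiv\mathbf a$ and that $h(\alpha_k)$ divides $p$. Then there is a unique $\alpha\in\mathcal Y(\widehat A)$ with $\pi(\alpha)=\mathbf a$ and $\alpha\equiv\alpha_k\bmod p^{k-r}$.*

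*Proof.* Locally on $G$, embed $\mathcal Y\times_\Delta G$ in $\Lambda^\vee\times\mathbb A^e$ with ideal $I$, and let $y$ denote the coordinates on $\mathbb A^e$. As $\pi$ is étale where $h\ne0$, there are $r$ and $F_1,\dots,F_e\in I$ with
$$\partial F/\partial y\equiv h^r\cdot\mathrm{Id}\bmod I,\qquad h^rI\subset(F)+I^2.$$

Lift the coordinates of $\alpha_k$ to $y_k\in\widehat A^e$ and put $y=y_k+p^{k-r}\epsilon$. After division by $h(\mathbf a,y_k)^rp^{k-r}$, the system $F(\mathbf a,y)=0$ reads
$$\epsilon=\mathrm{const}+p^{k-2r}(\text{polynomial in }\epsilon).$$
It has a unique solution.

The ideal $I'\subset p^{k-r}\widehat A$ generated by the values of $I$ at this solution satisfies $p^rI'\subset I'^2\subset p^{k-r}I'$. Since $p$ is a nonzerodivisor, $I'\subset pI'$. Hence $I'=0$. ∎

**Lemma 3.4.** *The functor $\mathcal S$ is a scheme, affine and of finite type over $G$. Given $l$, there is a retraction $\widetilde{\mathcal S}\to\mathcal S$ which preserves $b$, $q$ and $\alpha\bmod p^{l+2}$. Locally on $G$ it identifies $\widetilde{\mathcal S}$ with $\mathcal S\times\mathbb A^\infty$.*

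*Proof.* Take $k=l+2r+2$. Consider quadruples $(b,q,\mathbf a,\alpha_k)$, where $\mathbf a$ is polynomial of the allowed degrees and the defining conditions hold modulo $p^k$. They form a scheme, affine and of finite type over $G$. Lemma 3.3 gives a left inverse to the truncation map from $\mathcal S$ to this scheme. So $\mathcal S$ is the closed subscheme fixed by an idempotent endomorphism.

For a point of $\widetilde{\mathcal S}$, divide each coordinate of $\pi(\alpha)$ by the monic polynomial of degree $H_j\cdot\gamma+m+1$ of the form $z^ip^k$. Apply Lemma 3.3 with the remainders as $\mathbf a$. This defines the retraction. The quotients are arbitrary elements of $\widehat A\simeq A^{\mathbb N}$, and the same lemma recovers $\alpha$ from them and from the retracted point. ∎

Consider a closed point of $\widetilde{\mathcal S}$. Let $z_0=0,z_1,z_2,\dots$ be the distinct roots of $p$. Then $\alpha$ is a collection of nondegenerate arcs $\alpha_j$ with parameters $z-z_j$. Put $d_j=\operatorname{ord}h(\alpha_j)$, so that $\sum d_j=d$. On the central fiber their types satisfy $H\cdot\beta_j\le d_j$, so only finitely many types occur.

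By Weierstrass preparation, a deformation of this point over an Artin ring amounts to a deformation of $b$ together with arbitrary deformations of the arcs $\alpha_j$ over the same point of $\Delta$.

Let $\mathfrak n$ be the ideal on a fiber of $\mathcal Y$ generated by all Jacobians $df_1\wedge\dots\wedge df_N/\omega$. It contains $h$. Put
$$\delta=\delta_{\gamma,m}=\dim G_0+N(m+1)+\theta\cdot\gamma.$$
This equals $\dim G_0$, plus the number of coefficients of the polynomial map $\pi(\alpha)$, minus $d$.

For a cylinder $C\subset C_\beta$, let $S(\beta,C)\subset S$ be the locally closed set where $\alpha_0$ has type $\beta$ and $\bar\alpha_0\in C$.

**Lemma 3.5.**

(i) *At a closed point $s$, the tangent space to the fiber of $\mathcal S\to\Delta$ has dimension $\delta+\sum_j\operatorname{ord}_{\alpha_j}\mathfrak n$. If $\mathcal Y\to\Delta$ is smooth at the centers of all $\alpha_j$, then $\mathcal S\to\Delta$ is smooth of relative dimension $\delta$ at $s$.*

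(ii) *We have $\dim S(\beta,C)\le\delta-\theta\cdot\beta-\operatorname{codim}C$. At a general point of a component of this dimension, all $\alpha_j$ with $j\ge1$ have type $0$. In particular, $\dim S\le\delta$.*

*Proof.* (i) The first order deformations of $\alpha_j$ in its fiber form a free $\mathbb C[[z-z_j]]$-module $T_{\alpha_j}$ of rank $N$. The map $d\pi$ embeds it in $\mathbb C[[z-z_j]]^N$ with colength $d_j-\operatorname{ord}_{\alpha_j}\mathfrak n$.

So the tangent space is the kernel of a linear map from the variations of $b$ and of the polynomial $\pi(\alpha)$ to the sum of these cokernels. This map is surjective because $m$ is large, which gives the formula. Smoothness follows from Lemma 3.4 and the above description of deformations.

(ii) Let $Z$ be a component. Put $C^{(0)}=C$ and $C^{(j)}=C_{\beta_j}$ for $j\ge1$, and choose $l$ so that these cylinders are defined in $\mathcal L_lX$. After shrinking $Z$ and passing to an étale cover, the $z_j$ are regular functions, the $d_j$ and $\beta_j$ are constant, and the $l$-jet of $\bar\alpha_j$ stays in a smooth locally closed subset of $C^{(j)}$.

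Let $u$ be the number of $j\ge1$ with $\beta_j\ne0$. The tangent vectors to $Z$ killed by the corresponding $dz_j$ form a subspace of codimension at most $u$. Such vectors deform $\alpha'_j$ within a subspace $T'_j\subset T_{\alpha'_j}$ of codimension at least $\operatorname{codim}C^{(j)}$, and $T_j'$ contains $(z-z_j)^{l+1}T_{\alpha'_j}$.

The differential of $\alpha'_j\mapsto\pi((z-z_j)^{\beta_j}\alpha'_j)$ has colength $d_j+\theta\cdot\beta_j$, since $\omega$ has degree $\theta$. Counting as in (i), we get
$$\dim Z\le\delta+u-\sum_{j\ge0}\big(\theta\cdot\beta_j+\operatorname{codim}C^{(j)}\big).$$
By Lemma 3.1, the right side is at most $\delta-\theta\cdot\beta-\operatorname{codim}C-u$. ∎

For a stratum $\xi$, let $[\xi]$ be the cycle on $S$ obtained by summing the closures of the components of $S(\xi)$ of dimension $\delta-|\xi|$. We extend this notation linearly.

For $\gamma=0$ we have $q=1$, and $S_{0,m}$ is the open subset $\{h(\alpha(0))\ne0\}$ of $G_0\times\mathcal L_mY^\circ$.

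Now let $\alpha=z^\beta\alpha'$ be any nondegenerate arc, and choose $b$ with $h(\alpha'(0))\ne0$. Then $(b,z^{H\cdot\beta},\alpha)$ is a point of $\widetilde{\mathcal S}$ for $\gamma=\beta$. We call $S_{\beta,m}$, pointed by the retraction of this point, a *chart* of $\alpha$.

Multiplication by $z^\beta$ identifies the subset $\{\bar\alpha\in C_\beta\}$ of $S_{0,m}$ with the locus of type $\beta$ in $S_{\beta,m}$. By uniqueness in Lemma 3.3, the marked point of the chart corresponds to $b$ and the $m$-jet of $\alpha'$.

**Lemma 3.6.** *Fix $l$. Let $s\in S$ be the retraction of a point with arcs $\alpha_j$. Let $(S^j,s_j)$ be charts of these arcs, with corresponding numbers $\delta_j$. For some $e$ there is a formally smooth morphism of formal neighborhoods*
$$\widehat S_s\times\widehat{\mathbb A}^e\longrightarrow\prod_j\widehat{S^j}_{s_j}$$
*of relative dimension $\delta+e-\sum\delta_j$. It commutes with the maps $S\to\mathcal L_lY$ and $S^0\to\mathcal L_lY$ given by the jet at $z=0$.*

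*Proof.* Denote the target by $\mathcal F$. Lemma 3.4 and the description of deformations give an isomorphism
$$\widehat S_s\times\widehat{\mathbb A}^\infty\simeq\mathcal F\times\widehat{\mathbb A}^\infty$$
of functors on Artin rings, compatible with the jets. Restrict the projection onto $\mathcal F$ to a finite-dimensional linear subspace $\widehat{\mathbb A}^e$ on which the tangent map is still surjective.

Take a small extension of Artin rings and a point of $\widehat S_s\times\widehat{\mathbb A}^e$ whose image in $\mathcal F$ has a given lift. The point lifts to $\widehat S_s\times\widehat{\mathbb A}^\infty$. Changing the second component gives a lift to $\widehat S_s\times\widehat{\mathbb A}^e$. Its image differs from the given lift by a tangent vector, which we can correct. This proves formal smoothness.

The relative dimension is the difference of the tangent dimensions, and Lemma 3.5(i) computes it. Here we use that the retractions preserve $\operatorname{ord}_{\alpha_j}\mathfrak n$, which is at most $d_j$. ∎

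The next lemma says that a rational equivalence between cylinders extends to all the spaces $S$, with correction terms independent of $\gamma$.

**Lemma 3.7.** *Let $W\subset\mathcal L_lX$ define an irreducible invariant cylinder of codimension $c-1$. Let $\varphi\ne0$ be a rational function on $W\times_XY^\circ$ which is semi-invariant under $T$ and rotations. Then there is a finite integral combination $\Xi$ of strata of level $c$ such that:*

(i) *the part of $\Xi$ of type $0$ is $\operatorname{div}\varphi$;*

(ii) *for every $\gamma$, the divisor of $\varphi$ on the cycle $[(0,W)]$ of $S_{\gamma,m}$ is $[\Xi]$.*

*Proof.* By Lemma 3.5(ii), $\varphi$ is regular and invertible at the generic points of $[(0,W)]$. Its divisor $\Gamma=\sum n_ZZ$ has pure dimension $\delta-c$. Consider the constructible function
$$\nu_S(s)=\sum n_Z\operatorname{mult}_sZ.$$

The cycle $\Gamma$ is determined by the map $S\to\mathcal L_lY$ and the number $\delta$. Its formation commutes with completion and with formally smooth morphisms, provided $\delta$ is shifted by the relative dimension. These operations also preserve multiplicities.

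Apply Lemma 3.6. By Lemma 3.5(ii), the components of $S^0(0,W)\times\prod_{j\ge1}S^j$ of dimension $\sum\delta_j-c+1$ are exactly the products of components of dimensions $\delta_0-c+1,\delta_1,\delta_2,\dots$. Therefore
$$\nu_S(s)=\nu_{S^0}(s_0)\prod_{j\ge1}e_j,\tag{4}$$
where $e_j$ is the multiplicity at $s_j$ of the union of the $\delta_j$-dimensional components of $S^j$. If $\alpha_j$ has type $0$, then $e_j=1$.

Taking $S$ itself to be a chart shows that $\nu(\alpha_0):=\nu_{S^0}(s_0)$ depends only on the arc $\alpha_0$. An element $g$ of $T(\mathbb C[[z]])\rtimes\mathbb C^*$ identifies the deformations of $\alpha$ with those of $g\alpha$. It preserves $W$ and $\operatorname{ord}\mathfrak n$, and it multiplies $\varphi$ by a constant. So the same argument gives $\nu(g\alpha)=\nu(\alpha)$.

By the description of charts, on arcs of type $\beta$ the function $\nu$ is thus a rotation-invariant constructible function of a finite jet of $\bar\alpha\in C_\beta$.

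Let $C$ be a component of the closure of $\{\nu\ne0\}\subset C_\beta$. The set $S_{\beta,m}(\beta,C)$ has dimension exactly $\delta_{\beta,m}-|(\beta,C)|$, and $\nu_{S_{\beta,m}}$ is generically nonzero on it. Hence $|(\beta,C)|\ge c$.

Define $\Xi$ as the sum of those $(\beta,C)$ of level exactly $c$, each weighted by the generic value of $\nu$. The sum is finite by Lemma 3.1. Computing in $S_{0,m}$ gives (i).

For (ii), let $Z\subset S$ be a subvariety of dimension $\delta-c$. Its coefficient in $\Gamma$ is $\nu_S(s)$ for general $s\in Z$. If this is nonzero, then by (4) the generic point of $Z$ lies in $S(\xi)$ for one of the strata $\xi=(\beta,C)$ just considered. Lemma 3.5(ii) forces $|\xi|=c$, and $Z$ is a component of $[\xi]$.

Conversely, let $Z$ be a component of $[\xi]$, with $\xi$ occurring in $\Xi$. By Lemma 3.5(ii), at a general point of $Z$ the function $\nu$ takes its generic value on $\xi$, and all other arcs have type $0$. By (4), the coefficient of $Z$ in $\Gamma$ is that value. ∎

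### Localization

Let $\mathbb C^*$ act on $\mathcal S_{\gamma,m}$ by $\alpha(z)\mapsto\lambda^\gamma\alpha(z/\lambda)$. This commutes with $T$. We use rational $(T\times\mathbb C^*)$-equivariant Chow groups. The divisor of a function of degree $L$ and $\mathbb C^*$-weight $k$ has class $L+k\hbar$.

The $\mathbb C^*$-fixed points are the triples $(b,z^d,z^\gamma y)$ with $h(y)\ne0$ and $z^\gamma y$ regular at $z=0$. So the fixed locus, divided by $T$, is closed in $\Omega$.

Push-forward from the fixed locus becomes an isomorphism after inverting the classes $L+k\hbar$ with $k\ne0$ [Bri], [EG]. To write its inverse, embed $\mathcal S$ equivariantly in a vector bundle over $G$. Then take the refined intersection with the fixed subbundle and divide by the Euler class of the moving part. This description shows that the inverse commutes with specialization to the fibers over $\Delta$.

Apply this inverse to $[\xi]$, push forward to $\Omega_0$, and use $H^*(\Omega_0)=H^*(X)$. We obtain a class
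$$\Phi_\gamma(\xi)\in H^*(X,\mathbb Q)[\hbar^{\pm1}],$$
whose dependence on $m$ we suppress.

For $P\in\operatorname{Sym}(M_{\mathbb Q})[\hbar]$, let $P^\gamma$ be the result of the substitution $L\mapsto L+(L\cdot\gamma)\hbar$. Put
$$E_\gamma=\prod_{i=1}^N\frac{w_i}{\prod_{k=-m}^{w_i\cdot\gamma}(w_i+k\hbar)}=w_{J(\gamma)}\prod_{i=1}^N\ \prod_{\substack{-m\le k\le w_i\cdot\gamma\\k\ne0}}(w_i+k\hbar)^{-1}.$$
The second expression makes sense in $H^*(X,\mathbb Q)[\hbar^{\pm1}]$.

**Lemma 3.8.**

(i) $\Phi_\gamma(0,\mathcal LX)=E_\gamma$.

(ii) $\Phi_\gamma(\beta,C)=\Phi_{\gamma-\beta}(0,C)$.

(iii) *$\Phi_0(\beta,C)=0$ if and only if $\beta\ne0$. If $C$ is the preimage of a subvariety $Z\subset X$, then $\Phi_0(0,C)=[Z]\,E_0$.*

(iv) *Let $J=\{j\mid w_j\cdot\gamma<\operatorname{ord}_\xi x_j\}$. Then $\Phi_\gamma(\xi)$ has no component in $H^{2i}(X)$ for $i<\operatorname{codim}V_J$.*

(v) *In Lemma 3.7, let $\varphi$ have degree $L$ and rotation weight $k$. Then $\Phi_\gamma(\Xi)=(L-k\hbar)^\gamma\,\Phi_\gamma(0,W)$.*

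*Proof.* (i) By Lemma 3.5, $\mathcal S\to\Delta$ is smooth of relative dimension $\delta$ away from $0$, and also at the generic points of the $\delta$-dimensional components of $S$. So $[(0,\mathcal LX)]$ is the specialization of $[\mathcal S_t]$. We may therefore compute for $t\ne0$, where $\mathcal Y_t=\mathbb A^N$.

There the fixed locus is cut out in $\Omega_t$ by the coordinates indexed by $J(\gamma)$, so it has class $w_{J(\gamma)}$. A tangent vector at $z^\gamma y$, with $b$ fixed, has the form $z^\gamma(y+\epsilon\eta)$ with $\eta_i\in z^{-w_i\cdot\gamma}\mathbb C[[z]]$. As $d\pi_y$ is invertible, the degree condition says that $\eta$ has no terms of degree greater than $m$. The coefficient of $z^{-k}$ in $\eta_i$ has class $w_i+k\hbar$. Dividing by the Euler class of the normal bundle gives $E_\gamma$.

(ii) Consider the map $(b,q,\alpha)\mapsto(b,z^{H\cdot\beta}q,z^\beta\alpha)$. It identifies the closed subscheme of $S_{\gamma-\beta,m}$ where $z^\beta\alpha$ is regular with a closed subscheme of $S_{\gamma,m}$. It is equivariant, it is compatible with the maps of the fixed loci to $\Omega_0$, and it takes $[(0,C)]$ to $[(\beta,C)]$.

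(iii) Only type $0$ occurs in $S_{0,m}$. Let $Z$ be the image of $C$ in $X$. The cycle $[(0,C)]$ is a cone over the preimage of $Z$ in the fixed locus, and all its weights have the same sign. The generic fiber of such a cone has nonzero equivariant multiplicity. So the term of $\Phi_0(0,C)$ of lowest cohomological degree is a nonzero multiple of $[Z]\ne0$. The last assertion follows from (i), since in that case the cycle is the pull-back of $Z$ to $S_{0,m}$.

(iv) The inequalities $\operatorname{ord}x_j(\alpha_0)\ge\operatorname{ord}_\xi x_j$ hold on the closure of $S(\xi)$. At a fixed point we have $x_j(\alpha_0)=z^{w_j\cdot\gamma}x_j(y)$. So the fixed points of this closure lie over $V_J$.

(v) On $S_{\gamma,m}$ the function $\varphi$ has degree $L$ and $\mathbb C^*$-weight $L\cdot\gamma-k$. ∎

Call a stratum $\xi$ *polynomial* if there is a homogeneous $P_\xi\in\operatorname{Sym}(M_{\mathbb Q})[\hbar]$ of degree $|\xi|$ such that
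$$\Phi_\gamma(\xi)=P_\xi^\gamma\,E_\gamma\qquad\text{for every }\gamma\text{ and all large }m.$$
By (ii) and (iii), $\Phi_\beta(\beta,C)\ne0$, so $P_\xi\ne0$. Since $E_0$ is a unit, the image of $P_\xi$ in $H^*(X,\mathbb Q)[\hbar]$ vanishes exactly when $\xi$ has nonzero type.

### Linear factors

Take $\gamma_0,\gamma_1\in M_{\mathbb R}^\vee$ with $w_i\cdot\gamma_0>0$ for all $i$. Suppose that the slopes $(w_i\cdot\gamma_1)/(w_i\cdot\gamma_0)$ agree only for equal classes $w_i$. An ordering $j_1,\dots,j_N$ of the indices by nondecreasing slope is called *admissible*. The sets $J_r=\{j_1,\dots,j_r\}$ are called *initial*. Indices with equal classes may be permuted freely in such an ordering.

**Lemma 3.9.** (i) *Every set $J(\beta)$ is initial.*

(ii) *For every $i$ there are an admissible ordering and a number $r$ such that $J_{r-1}$ is a face and $J_r$ contains all $j$ with $w_j=w_i$.*

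*Proof.* (i) Take for $\gamma_1$ a small general perturbation of $\beta+\epsilon\gamma_0$, where $0<\epsilon\ll1$.

(ii) Choose a maximal face $\sigma\not\ni i$. By (T2) we can take a general $\gamma_1\in w_i^\perp$ that is positive on the other $w_j$ with $j\notin\sigma$. Take $\gamma_0$ general, and place $i$ last among the indices of class $w_i$. All indices before $i$ lie in $\sigma$. ∎

Write $[w]_a=w(w-\hbar)\cdots(w-(a-1)\hbar)$, with $[w]_0=1$.

**Lemma 3.10.** *Let $\xi$ be a polynomial stratum and put $\mu_j=\operatorname{ord}_\xi x_j$. Fix an admissible ordering and $r\ge1$ such that $J_{r-1}$ is a face. Assume that $\operatorname{codim}V_J\ge|J|$ for all initial sets $J$ with $|J|\le r$. Then $\prod_{j\in J_r}[w_j]_{\mu_j}$ divides $P_\xi$.*

*Proof.* Fix one of the classes $w$ occurring in $J_r$ and an integer $k\ge0$. Put
$$I=\{j\in J_r\mid w_j=w,\ \mu_j>k\}.$$
We must show that $(w-k\hbar)^{|I|}$ divides $P_\xi$. Suppose instead that $P_\xi=(w-k\hbar)^eP'$, where $e<|I|$ and $w-k\hbar$ does not divide $P'$.

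Let $J$ be the set of indices that precede those of class $w$. The vectors in $w^\perp$ that are negative on the $w_j$ with $j\in J$, and positive on the remaining $w_j\ne w$, form a nonempty open cone. Since $w$ is primitive, the integral $\gamma$ with $w\cdot\gamma=k$ and $J(\gamma)=J$ are Zariski dense in the hyperplane $w\cdot\gamma=k$. Choose one with $P'(\gamma,1)\ne0$.

Then
$$\Phi_\gamma(\xi)=P_\xi^\gamma E_\gamma=w^ew_J\cdot(\text{a unit}).$$
The monomial $w^ew_J$ divides $w_{J_{r-1}}$, so it is nonzero in cohomology by (T1). Thus $\Phi_\gamma(\xi)$ has a nonzero component in $H^{2(e+|J|)}(X)$.

On the other hand, $w_j\cdot\gamma<\mu_j$ for all $j\in J\cup I$. This set is initial and has at most $r$ elements, so $\operatorname{codim}V_{J\cup I}\ge|J|+|I|>e+|J|$. This contradicts Lemma 3.8(iv). ∎

## 4. Proof of Theorem 1.2

It remains to establish Proposition 2.3.

### 4.1. Inductive hypothesis

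We prove the following two statements together, by induction on $c$.

- **(A$_c$)** Every stratum of level $c$ is polynomial.
- **(B$_c$)** Let $J$ be an initial set with $|J|=c$. If $J$ is not a face, then $V_J=\varnothing$. If $J$ is a face, then $R/(x_J)$ is a domain of dimension $N-c$.

The only stratum of level $0$ is $(0,\mathcal LX)$, so (A$_0$) is Lemma 3.8(i). The statement (B$_0$) is clear. Let $c\ge1$, and assume both statements for all smaller values.

Let $J=J_c=J_{c-1}\cup\{j\}$ be initial. If $J_{c-1}$ is not a face, then neither is $J$, and $V_J=\varnothing$.

If $J_{c-1}$ is a face, then the $x_i$ with $i\in J_{c-1}$ form a regular sequence, because $R$ is Cohen–Macaulay. By (2), the quotient $R/(x_{J_{c-1}})$ has Hilbert series $\prod_{i\notin J_{c-1}}(1-e^{w_i})^{-1}$, so it is nonzero in degree $w_j$. By (3), $x_j$ is nonzero in this domain. Hence the $x_i$ with $i\in J$ form a regular sequence.

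In particular,
$$\operatorname{codim}V_J\ge|J|\qquad\text{for all initial }J\text{ with }|J|\le c.\tag{5}$$

Now let $\xi=(\beta,C)$ be a stratum of level $c$.

### 4.2. Case: $\beta\ne0$

By Lemma 3.1, $\operatorname{codim}C<c$. So $(0,C)$ is polynomial.

The image of $C$ in $X$ has codimension less than $c$ and lies in $V_{J(\beta)}$. By Lemma 3.9(i) and (5), we get $|J(\beta)|<c$. Since $V_{J(\beta)}\ne\varnothing$, the inductive hypothesis shows that $J(\beta)$ is a face. Put
$$Q_-=\prod_{w_i\cdot\beta<0}[w_i]_{-w_i\cdot\beta},\qquad Q_+=\prod_{w_i\cdot\beta>0}[w_i]_{w_i\cdot\beta}.$$
As $\operatorname{ord}_Cx_i\ge-w_i\cdot\beta$, Lemma 3.10 gives $P_{(0,C)}=PQ_-$ for some polynomial $P$.

The definition of $E_\gamma$ yields the identity $Q_-^{\gamma-\beta}E_{\gamma-\beta}=Q_+^\gamma E_\gamma$. Hence, by Lemma 3.8(ii),
$$\Phi_\gamma(\beta,C)=P^{\gamma-\beta}Q_-^{\gamma-\beta}E_{\gamma-\beta}=\big(P^{-\beta}Q_+\big)^\gamma E_\gamma.$$
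The degree of $P^{-\beta}Q_+$ is $\operatorname{codim}C+\sum w_i\cdot\beta=c$. So $\xi$ is polynomial.

### 4.3. Case: $\beta=0$

Let $C$ be defined in $\mathcal L_lX$, and put $U=\mathcal L_lX\times_XY^\circ$. The Chow ring of $U$ is the Chow ring of $X$ modulo the ideal generated by divisors. So it vanishes in codimension $c$.

For a torus action, Chow groups are the groups of invariant cycles modulo divisors of semi-invariant rational functions on invariant subvarieties [FMSS, Theorem 1]. Apply this to $T$ and the rotations acting on $U$. We get an equality of cycles
$$C\times_XY^\circ=\sum_i\operatorname{div}\varphi_i,$$
where $\varphi_i$ is semi-invariant on $W_i\times_XY^\circ$, and $W_i$ is irreducible and invariant of codimension $c-1$.

Let $\Xi_i$ be given by Lemma 3.7. Then $\sum\Xi_i=\xi+\Xi'$, where $\Xi'$ is a combination of strata of level $c$ and nonzero type. By Lemma 3.8(v),
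$$\Phi_\gamma(\xi)=\sum_i(L_i-k_i\hbar)^\gamma\,\Phi_\gamma(0,W_i)-\Phi_\gamma(\Xi').$$
The strata on the right are polynomial by (A$_{c-1}$) and 4.2. This proves (A$_c$).

### 4.4. Proof of (B$_c$)

By 4.1 we may assume that $J=J_c$, where $J_{c-1}$ is a face. Then $\operatorname{Spec}R/(x_J)$ is Cohen–Macaulay of pure codimension $c$ in $Y$.

Let $\Sigma$ be one of its components, and let $\xi=(\beta,C)$ be given by Lemma 3.2. This stratum has level at most $c$, so it is polynomial. Since $\operatorname{ord}_\xi x_j\ge1$ for $j\in J$, Lemma 3.10 shows that $w_J$ divides $P_\xi$. Comparing degrees, we get
$$P_\xi=n_\Sigma\,w_J,\qquad n_\Sigma\in\mathbb Q^\times.$$

**4.4.1. Subcase: $J$ is not a face.** Then $P_\xi$ vanishes in cohomology, so $\beta\ne0$. Hence every section of an ample class has positive order along $\xi$, and $\Sigma\cap Y^\circ=\varnothing$. This holds for every $\Sigma$, so $V_J=\varnothing$.

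**4.4.2. Subcase: $J$ is a face.** Then $P_\xi$ is nonzero in cohomology, so $\beta=0$. Hence $\Sigma$ meets $Y^\circ$, and $\Sigma\cap Y^\circ$ is the preimage of a subvariety $Z_\Sigma\subset X$ of codimension $c$.

The cylinder $C$ lies over $Z_\Sigma$ and has codimension $c$. So it is the full preimage of $Z_\Sigma$, and Lemma 3.8(iii) gives $[Z_\Sigma]=n_\Sigma w_J$. By (T1), $n_\Sigma$ is a positive integer.

On the other hand, $w_J=\sum m_\Sigma[Z_\Sigma]$, where $m_\Sigma$ is the multiplicity of $\Sigma$ in $\operatorname{Spec}R/(x_J)$. Therefore $\sum m_\Sigma n_\Sigma=1$. So $\operatorname{Spec}R/(x_J)$ is irreducible and generically reduced. Being Cohen–Macaulay, it is integral. This completes the induction.

### 4.5. Log canonicity

We now know that every stratum is polynomial and that (5) holds for every $c$.

Let $F$ be a divisor over $X$, and take $C$ as in (1) with $k=1$. The polynomial $P_{(0,C)}$ is nonzero and has degree $a(F,X)$. By Lemmas 3.9(ii) and 3.10, for each class $w$ it is divisible by $\prod_{w_j=w}[w]_{\operatorname{ord}_Fx_j}$. For distinct classes these products are coprime, by (T2). Hence
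$$a(F,X)\ge\sum_{i=1}^N\operatorname{ord}_Fx_i.$$
This proves Proposition 2.3, and with it Theorem 1.2. ∎

### Concluding remark

The induction rests on the strict inequality $\theta\cdot\beta>0$ in 4.2. For the weak Fano manifold $\mathbb P(T_{\mathbb P^m}\oplus\mathcal O)$ this inequality fails on the lines of the section given by the quotient $\mathcal O$. That section has codimension $m$, yet it is the base locus of an $(m+1)$-dimensional space of sections of one of the classes $w_i$. So (5) fails there as well.
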